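\documentclass[12pt]{amsart}

\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\cH{{\mathcal H}}
\def\cM{{\mathscr M}}
\def\Sg{{\mathfrak H}_g}
\def\hL{\widehat{L}}

\begin{document}

\title{On the horizontal flow in isoperiodic leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the real Rel flow inside a single leaf of the isoperiodic foliation. On every leaf in $\cH(1,1)$ that does not consist of torus covers, the flow in almost every direction is shown to be recurrent but not ergodic. In every $SL(2,\RR)$-orbit closure, we identify the ergodic components of a typical homologically marked leaf, locally, with the level sets of an Oseledets flag. In genus two their dimension is not an integer.
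\end{abstract}

\maketitle

\section{Introduction}

We first describe isoperiodic leaves and the flows that they carry, with examples, and then state our results on the ergodic theory of these flows. Background on translation surfaces can be found in Zorich \cite{Zo}. The isoperiodic foliation is treated in detail by McMullen \cite{Mc2}, Minsky-Weiss \cite{MW} and Bainbridge-Smillie-Weiss \cite{BSW}.

\subsection{Leaves and their flows}

Let $\cH$ be a stratum of area one translation surfaces of genus $g\geq 2$, with labeled zeros and without marked points. Let $G=SL(2,\RR)$. By \cite{EM} and \cite{EMM} there are countably many $G$-orbit closures $\cM\subseteq\cH$. Each is the area one locus of an immersed suborbifold cut out by real linear equations in period coordinates, and each carries an ergodic $G$-invariant probability measure $m$ of Lebesgue class.

Let $Z$ be the space of real relative cohomology classes that satisfy the linear equations of $\cM$ and vanish on absolute homology. We assume that $r=\dim Z$ is positive. The orbit closure has \emph{rank one} if its real dimension is $3+2r$.

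\begin{defn} A \emph{leaf} of $\cM$ is a maximal connected integral manifold of $Z\otimes\CC$. The \emph{flow in direction $\theta$} on a leaf is translation by the elements of $e^{i\theta}Z$. For $\theta=0$ it is called the \emph{horizontal flow}, or \emph{real Rel}.
\end{defn}

Moving in a leaf changes the positions of the zeros relative to each other and fixes the absolute periods. A leaf has charts in $Z\otimes\CC$ whose transition maps are translations. We always give it the resulting topology and Lebesgue measure. Minsky and Weiss \cite{MW} proved that the flow in direction $\theta$ is an action of $Z\cong\RR^r$ on the set of surfaces with no saddle connection in that direction. Thus for almost every $\theta$ it is a measure preserving action on a conull subset of the leaf.

Let $\widehat\cH$ be the space of surfaces in $\cH$ together with a symplectic basis of integral absolute homology. A \emph{marked leaf} $\hL$ is a component of the preimage in $\widehat\cH$ of a leaf $L$. If no nonzero homology class has period zero, then $\hL\to L$ is an isomorphism. This is the case for almost every leaf of a stratum.

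\medskip

{\bf Example.} In $\cH(1,1)$ we have $r=1$, so each leaf is itself a translation surface. If the absolute periods form a lattice, then the leaf consists of torus covers. It is a finite branched cover of a torus with finitely many points removed (\cite{EMS}, \cite{Sc}), and by Kerckhoff-Masur-Smillie \cite{KMS} its flow is ergodic in almost every direction.

\medskip

{\bf Example.} The eigenform loci of Calta \cite{Ca} and McMullen \cite{Mc1} are orbit closures of rank one in $\cH(1,1)$. If the discriminant is not a square, the absolute periods form a group of rank four, so the leaves coincide with the marked leaves. The leaf through the regular decagon is of this kind.

\medskip

Calta and Wortman \cite{CW} made the horizontal flow a main tool in their study of horocycle invariant measures on eigenform loci. Their classification was completed in \cite{BSW}. See \cite{CWY} for other loci of rank one, and \cite{So} for an announcement concerning all strata.

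The horizontal flow itself has so far been studied as a flow on the ambient space. The isoperiodic foliation of a principal stratum is ergodic (\cite{Mc2}, \cite{CDF}, \cite{Ha}). Chaika and Weiss \cite{ChW} showed that the horizontal flow is mixing for Masur-Veech measure, using a measure classification of Brown, Eskin, Filip and Rodriguez Hertz. Winsor \cite{Wi} found explicit dense orbits, Hooper and Weiss \cite{HW} found divergent ones, and Ospina \cite{Os} found orbit closures with no affine structure. We know of no earlier result on the ergodic theory of the flow inside a leaf that is not closed.

\subsection{Statement of the main results.}

A flow on a leaf is \emph{conservative} if almost every orbit returns to each neighborhood of its initial point at an unbounded set of times.

\begin{defn} The ergodic components of a flow on a leaf \emph{have dimension $d$} if, for almost every point $N$, the component $\lambda_N$ through $N$ satisfies
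$$\lim_{\rho\to0}\frac{\log\lambda_N(B(N,\rho))}{\log\rho}=d.$$
\end{defn}

Here $\lambda_N$ is the conditional measure of Lebesgue measure, on a relatively compact neighborhood of $N$, with respect to the invariant sets of the whole leaf.

\begin{theorem}\label{T:two}
Let $L$ be any leaf in $\cH(1,1)$. For almost every $\theta$ the flow on $L$ in direction $\theta$ is conservative, and the following hold.
\begin{quote}
(i) If the absolute periods of $L$ form a lattice, the flow is ergodic.
\newline (ii) Otherwise the flow has an invariant measurable function all of whose level sets are null. In particular it is not ergodic.
\newline (iii) If $L$ lies in an eigenform locus of nonsquare discriminant, the ergodic components have dimension $1+c$, where $0<c<1$ and $c$ depends only on the locus.
\end{quote}
The conclusion of (iii) also holds for almost every leaf of $\cH(1,1)$, with a single constant $c$.
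\end{theorem}

Part (i) is the first example above, and is included to complete the dichotomy.

The second theorem says what the components are, in any genus. Let $a^t=\mathrm{diag}(e^t,e^{-t})$. A marked surface $N$ defines a Hodge norm $\|\cdot\|_N$ on the fixed vector space $H^1\cong\RR^{2g}$.

\begin{defn} The \emph{flag} $\xi(N)$ is the filtration of $H^1$ by the values of
$$\limsup_{n\to\infty}\frac1n\log\|v\|_{a^{-n}N}.$$
\end{defn}

\begin{theorem}\label{T:main}
Let $\cM$ be an orbit closure with $r\geq1$. There is a constant $c$ with $0\leq c<r$ such that, for $m$-almost every surface, the horizontal flow on its marked leaf $\hL$ has the following properties.
\begin{quote}
(i) The flag $\xi$ is invariant almost everywhere. Each point of $\hL$ has a neighborhood in which every invariant set agrees, up to measure zero, with a union of level sets of $\xi$.
\newline (ii) The ergodic components have dimension $r+c$.
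\newline (iii) The flow is conservative if and only if $c>0$.
\end{quote}
We have $c>0$ if $\cM\subseteq\cH(1,1)$, or if $\cM$ is a component of a stratum with at least two simple zeros. If $\cM$ has rank one, then the conclusions hold on every marked leaf in almost every direction, the flag being computed after that direction is rotated to the horizontal.
\end{theorem}

{\em Remark.} For a unipotent flow on a homogeneous space of finite volume, Ratner's theorem makes every ergodic component homogeneous. The known failures of such rigidity in strata (\cite{CSW}, \cite{Os}) come from foliations that are not uniquely ergodic, and so occur on null sets. Inside a leaf, it is the typical ergodic component that is fractal.

\medskip

{\em Remark.} These theorems concern Lebesgue measure on a leaf. They fall short of a classification of all invariant probability measures for the horizontal flow on $\cM$, which we do not obtain even for eigenform loci. Also, part (i) of Theorem~\ref{T:main} is local. It implies that at most countably many components share a flag, and we do not know whether two can.

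\subsection{Basis of the proof.}

Invariant functions come from boundary values of the period matrix along Teichm\"uller discs. The theorems of Fatou and Riesz are used here much as Imayoshi and Shiga \cite{IS} used them for holomorphic families. That Oseledets subspaces can obstruct ergodicity on an infinite translation surface was discovered by Fr\k{a}czek and Ulcigrai \cite{FU}, for periodic surfaces.

Recurrence comes from an identity between a horizontal and a vertical translation of a slit, which the diagonal group transports to all large scales. Avila and Hubert \cite{AH} used renormalization in a similar way for the wind-tree model.

The identification of the components is an entropy argument modeled on Kaimanovich's ray criterion for Poisson boundaries \cite{Ka}. We carry it out with increasing partitions, as in Ledrappier-Young \cite{LY} and Margulis-Tomanov \cite{MT}. The geometric input is that two surfaces in a marked leaf with the same flag have nearby period matrices under backward renormalization. They then often land in the same box, where a short horizontal translation joins their vertical plaques.

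\section{Renormalization and the period matrix}

For $z\in Z$, let $x^z$ and $y^z$ denote translation by $z$ and by $iz$. These are actions of $Z$ on the surfaces without horizontal, respectively vertical, saddle connections. They preserve $m$, they lift to $\widehat\cH$, and
\begin{equation}\label{e:scale}
a^tx^z=x^{e^tz}a^t,\qquad a^ty^z=y^{e^{-t}z}a^t.
\end{equation}
If $k_\theta$ is rotation by $\theta$, the flow in direction $\theta$ is $k_\theta x^zk_{-\theta}$.

We fix a Euclidean norm on $Z$. For small $v\in Z\otimes\CC$ we write $N+v$ for the surface obtained by adding $v$ to the period coordinates of $N$. A \emph{box} is a set $\{N+w+iz : |w|,|z|<\delta\}$ contained in one chart of a leaf. Fixing $w$ gives a \emph{vertical plaque} of the box, and fixing $z$ gives a \emph{horizontal plaque}.

Let $\Pi:\widehat\cH\to\Sg$ be the period matrix, with values in Siegel space, and let $d$ be the Siegel metric. The map $\Pi$ is equivariant for $Sp(2g,\ZZ)$, which acts on $\Sg$ by isometries. The distance $d(\Pi(N),\Pi(N'))$ is comparable to the maximum over $v\neq0$ of $\big|\log(\|v\|_N/\|v\|_{N'})\big|$.

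\begin{lemma}\label{l:torelli} On a marked leaf, $\Pi$ has countable fibers.
\end{lemma}

\begin{proof} By Torelli's theorem, $\Pi(N)$ determines the Riemann surface, which has countably many markings. The marked absolute periods are constant on the leaf, and they determine the $1$-form.
\end{proof}

\begin{lemma}\label{l:asymptotic} Suppose that $t_j\to\infty$ and that the surfaces $a^{-t_j}N$ lie over a compact subset of $\cH$. If $x^wN$ is defined, then
$$d\big(\Pi(a^{-t_j}N),\Pi(a^{-t_j}x^wN)\big)\to0.$$
\end{lemma}

\begin{proof} By (\ref{e:scale}), $a^{-t_j}x^wN=a^{-t_j}N+e^{-t_j}w$. Now use the continuity and equivariance of $\Pi$.
\end{proof}

We will use the theorem of Chaika and Eskin \cite{CE} in the following form. \emph{For every surface $N$ and almost every $\theta$, the path $a^{-t}k_{-\theta}N$, $t>0$, equidistributes in the orbit closure of $N$.} In particular it visits every open set that meets this orbit closure, at arbitrarily large times.

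\section{Boundary values: invariant functions}

Let $\Phi:\Sg\to\CC^k$ be bounded and holomorphic. By the Schwarz lemma, $\Phi$ is uniformly continuous for the metric $d$. When the limit exists, put
$$\Phi_\theta(N)=\lim_{t\to\infty}\Phi\big(\Pi(a^{-t}k_{-\theta}N)\big).$$

\begin{proposition}\label{p:boundary} Let $\hL$ be any marked leaf, and suppose that $\Phi\circ\Pi$ has countable fibers on $\hL$. Then for almost every $\theta$, the function $\Phi_\theta$ is defined almost everywhere on $\hL$, is invariant almost everywhere under the flow in direction $\theta$, and has null level sets.
\end{proposition}

\begin{proof} Let $\omega$ be the $1$-form of $N$. For $|\lambda|<1$, let $\Pi_N(\lambda)$ be the period matrix of the complex structure for which $\omega+\lambda\bar\omega$ is holomorphic. The Beltrami coefficient $\lambda\bar\omega/\omega$ depends holomorphically on $\lambda$. Hence $f_N=\Phi\circ\Pi_N$ is a bounded holomorphic function on the unit disc.

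The $1$-form of $a^{-t}k_{-\theta}N$ is
$$e^{-i\theta}\cosh t\,\big(\omega-e^{2i\theta}\tanh t\;\bar\omega\big).$$
Thus $\Phi_\theta(N)$ is the radial limit of $f_N$ at $-e^{2i\theta}$. By Fatou's theorem it exists for almost every $\theta$.

Let $D_\theta$ be the set of $N\in\hL$ for which this limit exists and $a^{-t}k_{-\theta}N$ returns over a compact set at arbitrarily large times. By \cite{CE} and Fubini's theorem, $D_\theta$ is conull for almost every $\theta$. By Lemma~\ref{l:asymptotic}, $\Phi_\theta$ takes the same value at any two points of $D_\theta$ on the same orbit.

For almost every pair $N,N'\in\hL$ we have $f_N(0)\neq f_{N'}(0)$. Then $f_N-f_{N'}$ is not identically zero, and by the theorem of F.~and M.~Riesz its radial limits are nonzero almost everywhere. So for almost every $\theta$, we have $\Phi_\theta(N)\neq\Phi_\theta(N')$ for almost every pair $N,N'$. For such $\theta$, each level set is null.
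\end{proof}

By Lemma~\ref{l:torelli}, the Cayley transform $\Phi(\tau)=(\tau-i)(\tau+i)^{-1}$ satisfies the hypothesis on every marked leaf.

\section{Connected sums: recurrence}

In this section $\cH$ has two simple zeros $p_1$ and $p_2$, and $Z$ consists of all real classes that vanish on absolute homology. Let $\iota$ be the involution of $\widehat\cH$ that exchanges these two labels and keeps the homology basis. It commutes with $G$ and takes leaves to leaves. Let $z_0\in Z$ be the class that moves $p_1$ by $1$, moves $p_2$ by $-1$, and fixes the other zeros.

Consider a connected sum of a torus and a surface of genus $g-1$, along a slit from $p_1$ to $p_2$ with holonomy $(v_1,v_2)$. For $\delta>0$, let $O_\delta$ be the set of these connected sums such that:
\begin{quote}
(a) $|v_1|>\delta$ and $v_2\neq0$;
\newline (b) the closed rectangle with horizontal and vertical sides that has the slit as a diagonal is embedded in both summands, and contains no other zero.
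\end{quote}
This is an open set. Since the area is one, $|v_2|<1/\delta$.

\begin{lemma}\label{l:turn} If a marked surface $N$ lies over $O_\delta$, then
$$x^{v_1z_0}N=\iota\, y^{v_2z_0}N.$$
\end{lemma}

\begin{proof} The translation $x^{v_1z_0}$ slides the endpoints of the slit along the horizontal sides of the rectangle. The translation $y^{v_2z_0}$ slides them along the vertical sides. In neither case do the endpoints meet, and in both cases the slit ends as the other diagonal. The first motion takes $p_1$ to the corner where the second takes $p_2$, and conversely. Throughout, absolute homology is the direct sum of the homologies of the two summands, so the markings agree.
\end{proof}

\begin{proposition}\label{p:recurrent} Let $\hL$ be a marked leaf. Suppose that almost every $N\in\hL$ has no horizontal saddle connection, and admits a $\delta>0$ such that $a^{-t}N$ lies over $O_\delta$ for an unbounded set of $t>0$. Then the horizontal flow on $\hL$ is conservative.
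\end{proposition}

\begin{proof} For such $N$ and $t$, apply Lemma~\ref{l:turn} to $a^{-t}N$, and then apply $a^t$. This gives
$$x^{e^tv_1z_0}N=\iota\,y^{e^{-t}v_2z_0}N,\qquad |v_1|>\delta,\quad |v_2|<1/\delta.$$
Therefore $\iota N\in\hL$, and there is a sequence $w_j\to\infty$ with $x^{w_j}N\to\iota N$ in the topology of the leaf.

Let $f$ be a positive, continuous, integrable function on $\hL$. Each passage near $\iota N$ contributes a definite amount to $\int_Zf(x^wN)\,dw$. So this integral is infinite for almost every $N$, which is Hopf's criterion for conservativity (\cite{Aa}, Section 1.6).
\end{proof}

\begin{lemma}\label{l:sum} If $L$ is any leaf in $\cH(1,1)$, then $GL$ meets some $O_\delta$. Every component of a stratum with two simple zeros meets some $O_\delta$, for a suitable choice of $p_1,p_2$.
\end{lemma}

\begin{proof} Every surface in $\cH(1,1)$ is a connected sum of two tori along a slit \cite{Mc1}. Shrink the slit, which keeps the surface in its leaf, and rotate.

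A stratum with two simple zeros contains connected sums with a torus along a short slit, and it is connected once the labels are forgotten \cite{KZ}.
\end{proof}

\section{Components are level sets: Entropy}

In this section we prove Theorem~\ref{T:main}. We replace $\cM$ by a component of its preimage in the level three cover of $\cH$, and we separate its self-intersections, which form a null set. Then $\cM$ is a manifold, and the marked space $\widehat\cM$ is a Galois cover of it with group $\Gamma\leq Sp(2g,\ZZ)$. The lifted measure $m$ is ergodic for
$$T=a^{-1}.$$
By (\ref{e:scale}), $T$ expands the $y$-orbits by the factor $e$ and contracts the $x$-orbits.

Both actions are free almost everywhere. Indeed, if $y^zM=M$ with $z\neq0$, then $a^tM$ is fixed by $y^{e^{-t}z}$ and so leaves every compact set. The argument for $x$ is the same.

\subsection{The flag}

The Hodge norm changes by at most a factor $e$ under $T$ \cite{Fo}, so Oseledets' theorem applies. Call $N$ \emph{regular} if it satisfies the conclusion of that theorem, is recurrent, and has no horizontal or vertical saddle connection.

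\begin{lemma}\label{l:flag} Let $N,N'\in\widehat\cM$ be regular.
\begin{quote}
(i) If $N'=x^wN$, then $\xi(N)=\xi(N')$.
\newline (ii) If $\xi(N)=\xi(N')$, then $d(\Pi(T^nN),\Pi(T^nN'))=o(n)$.
\end{quote}
\end{lemma}

\begin{proof} The growth rates that define the flags are limits. By Lemma~\ref{l:asymptotic} they agree along a subsequence, which proves (i).

For (ii), let $\chi_1<\dots<\chi_l$ be the exponents, let $H^1=\bigoplus E_j$ be the Oseledets splitting at $N$, and put $F_j=E_1\oplus\dots\oplus E_j$ and $F_0=0$. Growth is uniform on each $E_j$, and the angles between the summands decay subexponentially. Therefore, uniformly in $v=\sum v_j$,
$$\|v\|_{T^nN}=e^{o(n)}\max_je^{\chi_jn}|v_j|=e^{o(n)}\max_je^{\chi_jn}\,\mathrm{dist}(v,F_{j-1}),$$
where lengths and distances are taken in any fixed norm. The last maximum depends only on the flag.
\end{proof}

\subsection{Counting boxes}

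\begin{lemma}\label{l:boxes} Let $K\subseteq\cM$ be compact, and let $\delta>0$ be sufficiently small. There is a constant $C$ with the following property. For any marked leaf $\hL$ and any ball $B\subseteq\Sg$ of radius $R$, the set of $N\in\hL$ that lie over $K$ and have $\Pi(N)\in B$ is a union of at most $Ce^{CR}$ Borel sets, called \emph{cells}. Any two points of a cell differ by $w+iz$ with $|w|,|z|<\delta/2$, inside a box of radius $2\delta$.
\end{lemma}

\begin{proof} Choose a compact set $\widehat K\subseteq\widehat\cM$ that projects onto $K$. Cover it by finitely many sets $W_1,\dots,W_s$, each of diameter less than $\delta/2$ in a period chart that contains the boxes of radius $2\delta$ about its points.

The group $\Gamma$ is discrete and balls in $\Sg$ have at most exponential volume. So there are at most $C'e^{C'R}$ elements $\gamma\in\Gamma$ for which $\Pi(\gamma\widehat K)$ meets $B$, with $C'$ independent of $B$. Two points of $\hL\cap\gamma W_j$ have the same marked absolute periods, so they differ in the chart by an element of $Z\otimes\CC$. These intersections give the cells.
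\end{proof}

\subsection{An increasing partition}

For a measurable partition $\alpha$, we write $\alpha(M)$ for the atom containing $M$ and $m^\alpha_M$ for the conditional measure on it. The next lemma is standard (compare \cite{MT}, Section 9), and we include the construction.

\begin{lemma}\label{l:partition} There is a measurable partition $\eta$ of $\cM$ such that, with $\eta_n=T^{-n}\eta$, the following hold almost everywhere.
\begin{quote}
(i) $\eta(M)=\{y^zM: z\in V(M)\}$, where $V(M)$ is bounded and contains a neighborhood of $0$. The measure $m^\eta_M$ is normalized Lebesgue measure on $V(M)$.
\newline (ii) $\eta_{n+1}$ refines $\eta_n$. The atoms $\eta_n(M)$ shrink to $M$ as $n\to\infty$, and they eventually contain any bounded piece of the $y$-orbit of $M$ as $n\to-\infty$.
\newline (iii) $H(\eta_1\mid\eta)=r$.
\end{quote}
\end{lemma}

\begin{proof} Take a small transversal $\Sigma$ to the $y$-orbits and $\rho>0$ such that $(z,P)\mapsto y^zP$ is an embedding for $|z|<2\rho$ and $P\in\Sigma$. Let $\alpha$ be the partition whose atoms are the sets $\{y^zP:|z|<\rho\}$, together with the complement of their union. Put $\eta=\bigvee_{n\geq0}T^n\alpha$. Then $T^{-1}\eta$ refines $\eta$.

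Almost every $a^nM$ lies in one of the bounded atoms of $\alpha$ for some $n\geq0$, so $V(M)$ is bounded. The set of $M$ such that $y^zM\notin\alpha(M)$ for some $|z|<\varepsilon$ has measure $O(\varepsilon)$. By (\ref{e:scale}) and the Borel-Cantelli lemma, $V(M)$ contains a neighborhood of $0$. The conditional measures are Lebesgue because $y$ preserves $m$. This proves (i).

The atom $\eta_n(M)$ is parametrized by $e^{-n}V(T^nM)$. So (ii) follows from Poincar\'e recurrence.

Finally,
$$-\log m^\eta_M(\eta_1(M))=r+\log|V(M)|-\log|V(TM)|.$$
This function is nonnegative, so its Birkhoff averages converge almost everywhere to its integral. They also converge in measure to $r$. This proves (iii).
\end{proof}

\subsection{Two refinements}

We lift $y$-orbits to $\widehat\cM$ by choosing a lift $\widehat M$ of one point and lifting $y^zM$ to $y^z\widehat M$. Among surfaces with no horizontal or vertical saddle connection, declare $M$ and $y^zM$ to be \emph{related} if
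$$y^z\widehat M=x^w\widehat M\quad\text{for some }w\in Z.$$
This does not depend on the lift. It is the return relation of the horizontal flow on a marked leaf to a vertical orbit, and it is preserved by $T$.

If $y^z\widehat M=x^w\widehat M$, then $y^{z+z'}\widehat M=x^wy^{z'}\widehat M$ for all small $z'$. By transversality, the solutions $(z,w)$ for a given $\widehat M$ form a discrete set. So the relation is a countable Borel equivalence relation, and on each $y$-orbit it is generated by countably many partial translations. In particular, its restriction to pairs of points in the same atom of $\eta$ preserves $m$.

Let $\zeta$ be the partition into ergodic components of this restricted relation. For almost every $M$, the measure $m^\zeta_M$ is ergodic, and it is preserved by every Borel injection between subsets of $\eta(M)$ that sends each point to a related point.

Let $\zeta'$ be the partition obtained by dividing each lifted atom of $\eta$ into level sets of $\xi$. By Lemma~\ref{l:flag}(i), $\zeta$ refines $\zeta'$, and $\zeta'$ refines $\eta$. We have
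\begin{equation}\label{e:markov}
T^{-1}\zeta=\zeta\vee\eta_1,\qquad T^{-1}\zeta'=\zeta'\vee\eta_1.
\end{equation}
The second equality holds because $\xi\circ T=\xi$. For the first, note that $\eta_1$ divides each atom of $\eta$ into countably many pieces. An invariant set for the relation restricted to one piece is the intersection of that piece with an invariant set for the whole atom, namely its saturation.

Put
$$c=H(\eta_1\mid\zeta),\qquad c'=H(\eta_1\mid\zeta').$$
Then $0\leq c\leq c'\leq r$. By (\ref{e:markov}),
$$m^\zeta_M(\eta_n(M))=\prod_{j=0}^{n-1}m^\zeta_{T^jM}(\eta_1(T^jM)),$$
and likewise for $\zeta'$ and for $\eta$. Hence $H(\eta_n\mid\zeta)=nc$ and $H(\eta_n\mid\zeta')=nc'$. By the ergodic theorem, for almost every $M$,
\begin{equation}\label{e:smb}
-\frac1n\log m^\zeta_M(\eta_n(M))\to c,\qquad-\frac1n\log m^{\zeta'}_M(\eta_n(M))\to c'.
\end{equation}

\begin{lemma}\label{l:equality} If $c=c'$, then $\zeta=\zeta'$. If $c=r$, then $\zeta=\eta$.
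\end{lemma}

\begin{proof} If $c=c'$, then $H(\eta_n\mid\zeta)=H(\eta_n\mid\zeta')<\infty$ for every $n$. By strict concavity of entropy, $m^\zeta_M$ and $m^{\zeta'}_M$ agree on all atoms of $\eta_n$, for almost every $M$. These partitions increase to the partition into points, so the two measures are equal. The second statement is proved in the same way, with $\eta$ in place of $\zeta'$.
\end{proof}

\subsection{The entropies agree}

By Lemma~\ref{l:partition} we can choose a compact set $K$ with $m(K)>1/2$, a number $\delta>0$ small enough for Lemma~\ref{l:boxes}, and an integer $k\geq1$, such that for all $M\in K$,
\begin{equation}\label{e:K}
\eta_k(M)\subseteq\{y^zM:|z|<\delta/2\},\qquad\{y^zM:|z|<\delta\}\subseteq\eta(M).
\end{equation}
Let $C$ be the constant from Lemma~\ref{l:boxes}.

\begin{proposition}\label{p:entropy} We have $c=c'$, and hence $\zeta=\zeta'$.
\end{proposition}

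\begin{proof} Fix $\varepsilon>0$. Fix a typical atom $A$ of $\zeta'$, with conditional measure $\nu$, and a regular point $M_0\in A$. Lift the atom of $\eta$ that contains $A$.

Let $E_n$ be the set of regular $M\in A$ for which $m^\zeta_M$ has the invariance property stated above, and for which
\begin{quote}
(a) $T^nM\in K$,
\newline (b) $\nu(\eta_n(M))\leq e^{-n(c'-\varepsilon)}$,
\newline (c) $m^\zeta_M(\eta_{n+k}(M))\geq e^{-n(c+\varepsilon)}$, and
\newline (d) $d(\Pi(T^n\widehat M),\Pi(T^n\widehat M_0))\leq\varepsilon n$.
\end{quote}
By (\ref{e:smb}) and Lemma~\ref{l:flag}(ii), conditions (b), (c) and (d) hold on a set whose $\nu$-measure tends to $1$. By the ergodic theorem, the Ces\`aro averages of $\nu(T^{-n}K)$ tend to $m(K)$. Therefore $\nu(E_n)\geq1/3$ for infinitely many $n$. Fix such an $n$.

The points $T^n\widehat M$, for $M\in E_n$, lie in a single marked leaf. By (a), (d) and Lemma~\ref{l:boxes}, they fall into at most $Ce^{C\varepsilon n}$ cells. So one cell receives a subset of $E_n$ of measure at least $(3C)^{-1}e^{-C\varepsilon n}$. By (b), this subset contains points $M_1,\dots,M_J$ in distinct atoms of $\eta_n$, where
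\begin{equation}\label{e:J}
J\geq(3C)^{-1}e^{n(c'-\varepsilon-C\varepsilon)}.
\end{equation}

Write $T^n\widehat M_j=T^n\widehat M_1+w_j+iz_j$ with $|w_j|,|z_j|<\delta/2$. For $|z|<\delta/2$ we have
$$x^{w_j}y^z\,T^n\widehat M_1=y^{z-z_j}\,T^n\widehat M_j.$$
By (\ref{e:K}), the right side lies over $\eta(T^nM_j)$. Apply $T^{-n}$, and put
$$D=\{y^zM_1:|z|<e^{-n}\delta/2\}\subseteq\eta_n(M_1).$$
We obtain an injection of $D$ into $\eta_n(M_j)$ that sends each point without a horizontal saddle connection to a related point. These injections preserve the probability measure $m^\zeta_{M_1}$, and their $J$ images are disjoint. Hence $m^\zeta_{M_1}(D)\leq1/J$.

By (\ref{e:K}) again, $\eta_{n+k}(M_1)\subseteq D$. So (c) gives $J\leq e^{n(c+\varepsilon)}$. Comparing with (\ref{e:J}) and letting $n\to\infty$, we find that $c\geq c'-(C+2)\varepsilon$. The constant $C$ does not depend on $\varepsilon$, so $c=c'$. Now apply Lemma~\ref{l:equality}.
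\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}

A null subset of $\cM$ meets almost every leaf in a null set. So the statements proved above for almost every surface hold, on almost every marked leaf, for almost every vertical plaque of every box.

\medskip

{\em Part (i).} The flag is invariant by Lemma~\ref{l:flag}(i). By Proposition~\ref{p:entropy}, the ergodic components of the return relation on almost every atom of $\eta$ are the level sets of $\xi$. Applying powers of $T$ and using Lemma~\ref{l:partition}(ii), we get the same statement for every bounded piece of almost every $y$-orbit.

Now take a box in $\hL$ and a typical vertical plaque in it. An invariant set of the flow meets the box in a union of horizontal plaques, and its intersection with the vertical plaque is invariant under the return relation. Conversely, every invariant set of the return relation arises in this way, from its saturation. So the ergodic components of the flow in the box are the products of those of the return relation with Lebesgue measure on horizontal plaques. This proves (i).

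\medskip

{\em Part (ii).} If $T^nM\in K$, then by (\ref{e:K}),
$$\eta_{n+k}(M)\subseteq\{y^zM:|z|<e^{-n}\delta\}\subseteq\eta_n(M).$$
By the ergodic theorem, the ratio of consecutive such $n$ tends to $1$. Then (\ref{e:smb}) shows that $m^\zeta_M$ has local dimension $c$ at $M$. The horizontal plaques contribute $r$.

\medskip

{\em Part (iii).} If $c>0$, the measures $m^\zeta_M$ are ergodic and have no atoms. Their restrictions to any small plaque have the same two properties, so almost every point is related to infinitely many points of each small plaque about it. Thus almost every orbit meets each box about its initial point in infinitely many horizontal plaques, and the flow is conservative.

If $c=0$, then $m^\zeta_M(\eta_n(M))=1$ for all $n$, so $m^\zeta_M$ is the point mass at $M$. By its invariance, $M$ is related to no other point of $\eta(M)$. Since $x$ acts freely, the orbit of $\widehat M$ meets a sufficiently small box about $\widehat M$ in only one horizontal plaque. So the flow is not conservative.

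\medskip

{\em The bounds on $c$.} Let $\Phi$ be the Cayley transform. By Proposition~\ref{p:boundary}, the rotation invariance of $m$ and Fubini's theorem, $\Phi_0$ is an invariant function with null level sets on almost every marked leaf. If $c=r$, then $\zeta=\eta$ by Lemma~\ref{l:equality}. Then $\Phi_0$ would be constant almost everywhere on almost every lifted atom of $\eta$, and hence on some box of almost every marked leaf. So $c<r$.

Suppose that $\cM\subseteq\cH(1,1)$, or that $\cM$ is a component of a stratum with two simple zeros. Then $\cM$ meets some $O_\delta$ by Lemma~\ref{l:sum}. Since $T$ is ergodic, Proposition~\ref{p:recurrent} applies to almost every marked leaf, and $c>0$ by part (iii).

\medskip

{\em Rank one.} Let $\hL$ be any marked leaf. The action map $G\times\hL\to\widehat\cM$ is a local diffeomorphism, so the conclusions hold for the horizontal flow on $g\hL$ for almost every $g\in G$. Write $g=bk_{-\theta}$, where $b$ is upper triangular with positive diagonal. The element $b$ is linear in the charts of leaves, and it takes horizontal orbits to horizontal orbits. It preserves $\xi$, because $a^{-n}ba^n$ is bounded for $n\geq0$. So the conclusions hold on $k_{-\theta}\hL$ for almost every $\theta$.

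This completes the proof of Theorem~\ref{T:main}.

\section{Genus two}

We now prove Theorem~\ref{T:two}. Let $L$ be a leaf in $\cH(1,1)$ and let $\hL$ be a marked leaf over it.

\subsection{Recurrence on every leaf}

Near any point, an orbit closure is a finite union of linear pieces. Each piece either contains a given chart of $L$ or meets it in a null set. Since $L$ is connected, an orbit closure either contains $L$ or meets it in a null set. There are countably many orbit closures, so the orbit closure of almost every $N\in L$ contains $L$.

By Lemma~\ref{l:sum}, that orbit closure meets some $O_\delta$. By \cite{CE}, for almost every $\theta$ the path $a^{-t}k_{-\theta}N$ enters $O_\delta$ at arbitrarily large times. Fubini's theorem and Proposition~\ref{p:recurrent} show that, for almost every $\theta$, the flow in direction $\theta$ is conservative on $\hL$, and hence on $L$.

\subsection{First case: periods of rank two}

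Let $p:H_1(\ZZ)\to\CC$ be the homomorphism of marked absolute periods on $\hL$. Its image spans $\CC$ over $\RR$, so it has rank two, three or four. If the rank is two, the image is a lattice, and (i) follows from \cite{KMS} as explained in the introduction.

In the other two cases we use the fact that $L$ is the quotient of $\hL$ by a subgroup $\Gamma_L\leq Sp(4,\ZZ)$ whose elements satisfy $p\circ\gamma=p$.

\subsection{Second case: periods of rank three}

The kernel of $p$ is generated by a primitive class $A_1$. We extend it to a symplectic basis and compute period matrices $\tau$ in this basis.

If $\gamma\in\Gamma_L$, then $\gamma h-h\in\ZZ A_1$ for all $h$. Since $\gamma$ is symplectic, it is a power of the transvection along $A_1$. It therefore acts on $\tau$ by adding an integer to $\tau_{11}$, and the bounded holomorphic function
$$\Phi(\tau)=\exp(2\pi i\tau_{11})$$
is $\Gamma_L$-invariant.

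Since $p(A_1)=0$, the $1$-form of a surface in $\hL$ is a multiple of the second normalized differential. So $p$ determines $\tau_{12}$ and $\tau_{22}$. By Lemma~\ref{l:torelli}, $\Phi\circ\Pi$ has countable fibers on $\hL$. The functions $\Phi_\theta$ of Proposition~\ref{p:boundary} descend to $L$, which proves (ii) in this case.

\subsection{Third case: periods of rank four}

Now $p$ is injective, so $\Gamma_L$ is trivial and $L=\hL$. Proposition~\ref{p:boundary}, applied to the Cayley transform, proves (ii).

This case includes every leaf of an eigenform locus of nonsquare discriminant, and almost every leaf of $\cH(1,1)$. Apply Theorem~\ref{T:main} with $r=1$. It gives $0<c<1$ and components of dimension $1+c$. For an eigenform locus this holds on every leaf in almost every direction, because the rank is one. For the stratum it holds on almost every leaf in almost every direction, because $m$ is invariant under rotations.

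This completes the proof of Theorem~\ref{T:two}.

\end{document}
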